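\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\id}{id}

\title{Orbit equivalence of Bernoulli shifts over surface groups and free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A20, 37A35, 28D15}

\begin{document}

\begin{abstract}
We prove that every Bernoulli shift over the fundamental group of a closed surface of Euler characteristic $\chi<0$ is orbit equivalent to every Bernoulli shift over the free group of rank $1-\chi$. In particular, all Bernoulli shifts over such a surface group are orbit equivalent to one another.

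The main step is an orbit equivalence between Bernoulli shifts over $\bF_2$ that carries the commutator $[a,b]$ to a free generator. It is obtained as a limit of sparse, invertible edge slidings along the orbits of that generator.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countably infinite group and let $(B,\beta)$ be a standard probability space, always assumed not to be a single atom. The \textbf{Bernoulli shift} over $G$ with \textbf{base} $B$ is the free probability-measure-preserving (pmp) action on $(B^G,\beta^G)$ given by $(gx)(g')=x(g'g)$. Two pmp actions are \textbf{orbit equivalent} if an isomorphism of the underlying spaces carries orbits onto orbits. Two ergodic actions are \textbf{stably orbit equivalent} if this holds after both orbit relations are restricted to sets of positive measure.

All Bernoulli shifts over amenable groups are orbit equivalent \cite{Dye,OW}, while over an ICC group with property (T) the orbits determine both the group and the action \cite{Popa}. Bowen proved that all Bernoulli shifts over the free group $\bF_n$ are orbit equivalent \cite{Bowen:Coinduced}, and that they are stably orbit equivalent as $n$ ranges over $2\le n<\infty$ \cite{Bowen:Stable}. Meesschaert, Raum and Vaes \cite{MRV} extended this to free products of amenable groups. Bowen \cite{Bowen:Markov} later placed all properly ergodic Markov chains over $\bF_n$ in the Bernoulli class, and gave a list of related problems.

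These arguments rest on a free product decomposition of the acting group. The natural test case without one is the fundamental group of a closed hyperbolic surface, which is one-ended but measure equivalent to a free group. To our knowledge it has been open whether its Bernoulli shifts are orbit equivalent to those of a free group, and even whether two of them with different base entropies are orbit equivalent to each other. We show that both are true.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a closed connected surface, orientable or not, with Euler characteristic $\chi<0$. Then every Bernoulli shift over $\pi_1(\Sigma)$ is orbit equivalent to every Bernoulli shift over $\bF_{1-\chi}$.

More generally, let $H$ be a countable group and let $h\in H$ have infinite order. Then every Bernoulli shift over $\langle H,a,b\mid [a,b]=h\rangle$ is orbit equivalent to the Bernoulli shift over $H*\bZ$ with base $[0,1]$.
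\end{thm}

Together with \cite{Bowen:Stable}, this puts the Bernoulli shifts over all these surface groups in one stable orbit equivalence class. Orbit equivalent free actions have isomorphic crossed products, so we also get $L(\Lambda\wr\pi_1(\Sigma))\cong L(\Lambda'\wr\bF_{1-\chi})$ for all nontrivial countable abelian groups $\Lambda$ and $\Lambda'$.

The closest earlier result is due to Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT}, who proved that every free pmp action of $\pi_1(\Sigma)$ is treeable. By Hjorth's theorem \cite{Hjorth}, a Bernoulli shift over $\pi_1(\Sigma)$ is therefore orbit equivalent to \emph{some} free action of $\bF_{1-\chi}$, but this does not identify the action. Similarly, Gaboriau \cite{Gaboriau} showed that the commutator $[a,b]=aba^{-1}b^{-1}$ generates a free factor of the orbit relation of some free action of $\bF_2$, and by \cite{CGMT} it does so for every free pmp action. Theorem \ref{thm:main} comes from the following sharpening for Bernoulli shifts.

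\begin{thm}\label{thm:commutator}
Let $\bF=\langle a,b\rangle$ and $\bF'=\langle w,t\rangle$ be free groups of rank two, and let $B$ be any base. There is an orbit equivalence $\Theta:B^{\bF}\to[0,1]^{\bF'}$ between the Bernoulli shifts such that $\Theta([a,b]x)=w\Theta(x)$ for almost every $x$.
\end{thm}

Here is an outline of the proof. Draw the Cayley tree of $\bF$ in the plane, so that the orbits of $[a,b]$ become its faces. Let each vertex keep one of its two outgoing edges, as its label dictates. The kept edges form one-ended trees, and the other edges link the faces together in a tree, just as the $t$-edges link the $w$-orbits in $\bF'$. The two pictures differ in their laws: the contour of a one-ended tree runs along infinitely many faces, and the labels on it have unbounded memory. We approximate the contour process by Markov chains that forget their past at sparser and sparser markers. We then pass from each chain to the next by sliding the links at the markers along the faces (Lemma \ref{lem:step}). Most of the work goes into making these slidings invertible, so that no information is lost in the limit.

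The method comes from Wr\'obel's proof \cite{Wrobel} that every free ergodic action of a free group is orbit equivalent to a totally weak mixing one. He fixes one transformation and slides a sparse set of the other edges along its orbits, in the sense of Miller and Tserunyan \cite{MT}, in order to reroute the long paths of a word that is not a generator. We reroute the contours in the same way, but prescribe their entire law. Rearranging edges along lines to change a Markov law also appears in \cite{Bowen:Stable,Bowen:Markov}, and Lemma \ref{lem:rematch} is a relative of those arguments. The duality between one-ended forests and spanning trees is from \cite{BLPS,Gaboriau,CGMT}, and the passage from the commutator to amalgams follows \cite{Gaboriau}. We understand that Shlyakhtenko has announced a von Neumann algebraic counterpart of Theorem \ref{thm:commutator}, that $[a,b]$ is freely complemented in $L(\bF_2)$. We do not use it.

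Our argument needs a handle to split off, so it leaves the following case untouched.

\begin{question}
Is a Bernoulli shift over a cocompact hyperbolic triangle group stably orbit equivalent to a Bernoulli shift over $\bF_2$?
\end{question}

\section{Preliminaries}

Throughout, all maps are Borel and null sets are ignored.

\subsection{Bernoulli shifts}
We use two theorems of Ornstein \cite{Ornstein}, both valid for infinite entropy. First, a nontrivial factor of a Bernoulli shift over $\bZ$ is isomorphic to a Bernoulli shift. Second, Bernoulli shifts over $\bZ$ whose bases have the same Shannon entropy in $(0,\infty]$ are isomorphic. Stepin \cite{Stepin} extended the second statement to every countable group containing $\bZ$.

The following lemma is a version for amalgams of the main theorem of \cite{Bowen:Coinduced}.

\begin{lemma}\label{lem:amalgam}
Let $G$, $G'$ and $H$ be countable groups containing a common infinite cyclic subgroup $C$. Suppose that there is an orbit equivalence $\Theta:B^G\to[0,1]^{G'}$ that commutes with $C$. Put $\Gamma=G*_CH$ and $\Gamma'=G'*_CH$. Then the Bernoulli shifts $B^\Gamma$ and $[0,1]^{\Gamma'}$ are orbit equivalent.
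\end{lemma}

\begin{proof}
Let $\pi:B^\Gamma\to B^G$ be the restriction map, which is $G$-equivariant. Let $\alpha:G'\times B^G\to G$ be the cocycle with $\Theta(\alpha(g',z)z)=g'\Theta(z)$. Each map $\alpha(\cdot,z)$ is a bijection $G'\to G$ that is the identity on $C$. Hence $g'\star x=\alpha(g',\pi x)x$ defines a pmp action of $G'$ on $B^\Gam$\unskip\footnote{Here and below $B^\Gam$ is $B^\Gamma$.} with the same orbits as $G$, and it agrees with the given action on $C$. Together with the given action of $H$, it defines an action $\star$ of $\Gamma'$ with the same orbits as $\Gamma$. At each point, a reduced word of $\Gamma'$ acts as a reduced word of $\Gamma$ of the same length. So $\star$ is free.

Define a $\Gamma'$-equivariant map $\Psi:B^\Gamma\to[0,1]^{\Gamma'}$ by $\Psi(x)(\gamma')=\Theta(\pi(\gamma'\star x))(e)$. The restriction of $\Psi(x)$ to a coset $G'\gamma'$ is then $\Theta(\pi(\gamma'\star x))$. Choose representatives $\gamma_0'=e,\gamma_1',\dots$ of the right cosets of $G'$ so that each $\gamma'_n$ with $n\geq1$ lies in $HG'\gamma'_m$ for some $m<n$. Write $\gamma'_n\star x=\gamma_n(x)x$ with $\gamma_n(x)\in\Gamma$. Then $\gamma_n(x)$ is determined by the values $\pi(\gamma'_m\star x)$ with $m<n$. The cosets $G\gamma_n(x)$ are distinct, because the points $\gamma'_n\star x$ lie in distinct $G'$-orbits, and these are $G$-orbits. Thus $\pi(\gamma'_n\star x)$ always reads a block of coordinates of $x$ that has not been read before. These values are therefore independent with law $\beta^G$, and $\Psi$ is measure preserving.

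Finally, the $\sigma$-algebra generated by $\Psi$ makes $\pi$ measurable and is invariant under $H$ and $G'$. Since $\alpha$ depends only on $\pi x$, it is also invariant under $G$. So it is the whole $\sigma$-algebra, and $\Psi$ is an isomorphism.
\end{proof}

\subsection{Trees of lines and edge slidings}
Let $S$ be an aperiodic pmp transformation of a standard probability space $(\Omega,\mu)$. Its \textbf{full group} $[S]$ consists of the pmp transformations of the form $\phi x=S^{n(x)}x$. It is complete for the bi-invariant metric $d_u(\phi,\psi)=\mu(\{x:\phi x\ne\psi x\})$. If $S$ is ergodic and $\theta,\tilde\theta$ are countably valued functions with the same law, then there is $\phi\in[S]$ with $\theta\circ\phi=\tilde\theta$ that fixes every point where $\theta=\tilde\theta$ (see \cite[\S7]{KM}).

Let $M$ be a pmp involution of $\Omega$. The $S$-orbits are called \textbf{lines}, and the points with $Mx\ne x$ are called \textbf{ports}. We say that $(\Omega,S,M)$ is a \textbf{tree of lines} if the multigraph whose vertices are the lines and whose edges are the pairs $\{x,Mx\}$ of ports is a forest.

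There is a more symmetric description. Let $\cT(S,M)$ be the multigraph whose vertices, called \textbf{nodes}, are the $M$-orbits, and in which each $x\in\Omega$ is an edge from the node of $S^{-1}x$ to the node of $x$. Then $(\Omega,S,M)$ is a tree of lines precisely when $\cT(S,M)$ is a forest. Since $\cT(SM,M)=\cT(S,M)$, it follows that $(\Omega,SM,M)$ is a tree of lines whenever $(\Omega,S,M)$ is.

Fix a tree of lines. A \textbf{labeling} is a map $\xi$ from $\Omega$ to a standard Borel space. The \textbf{line word} of $x$ is $(\xi(S^nx))_{n\in\bZ}$, and its law is the \textbf{line law}. A function is \textbf{line measurable} for $\xi$ if it is a function of the line word. An element of $[S]$ is line measurable if its exponent $n(x)$ is, and then so is its inverse.

A \textbf{type map} is a line measurable function $\tau$ with values in a countable set with an involution $i\mapsto\bar\imath$, such that $\tau(Mx)=\overline{\tau(x)}$, and such that $\tau$ takes a special value $\circ$ exactly off the ports. For a port $x$, deleting the edge $\{x,Mx\}$ cuts a tree of the forest of lines in two. We write $N(x)$ for the half containing $x$, as a labeled structure rooted at $x$, up to isomorphism. We say that $\xi$ is \textbf{glued over $\tau$} if $\tau$ is a type map and, for a random port $x$, the halves $N(x)$ and $N(Mx)$ are conditionally independent given $\tau(x)$. We add ``along $S$'' when the lines need to be specified.

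\begin{lemma}\label{lem:recipe}
A labeling with line law $\lambda$ is glued over $\tau$ if and only if the labeled tree of lines around a random point has the law given by the following recipe. Sample the root line from $\lambda$. At each unused port, of type $i$ say, attach by its root a new line sampled independently from $\lambda(\,\cdot\mid\tau=\bar\imath)$. Repeat.
\end{lemma}

\begin{proof}
Suppose that the labeling is glued. Since $M$ preserves $\mu$, the conditional law of the line word of $My$ given $N(y)$ is $\lambda(\,\cdot\mid\tau=\overline{\tau(y)})$. Reveal the lines around a random point $x$ one at a time, moving outwards. Each new line passes through $My$ for a port $y=gx$, where $g$ is a word in $S^{\pm1}$ and $M$. For fixed $g$ the point $y$ has law $\mu$. Both the event that $g$ is the word in question and the lines revealed so far are functions of $N(y)$. So the new line has the conditional law required by the recipe. Conversely, under the recipe the half attached at the root depends on the other half only through the type of the root.
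\end{proof}

We use two consequences without comment. First, if $\xi$ is glued over $\tau$, then so is any labeling that is line measurable for $\xi$ and for which $\tau$ is still line measurable. Second, suppose that $(\xi,\omega)$ has line law $\lambda\times\eta^\bZ$ and that $\tau$ is line measurable for $\xi$. Then $(\xi,\omega)$ is glued over $\tau$ if and only if $\xi$ is and, given the $\xi$-labeled tree, the values of $\omega$ are independent with law $\eta$.

For $\phi\in[S]$, replacing $M$ by $\phi M\phi^{-1}$ is an \textbf{edge sliding}: it moves the ends of the $M$-edges along the lines. It does not change the forest of lines. So it produces a tree of lines with the same orbit relation.

\begin{lemma}\label{lem:slide}
If $\xi$ is glued over $\tau$ in $(\Omega,S,M)$ and $\phi\in[S]$ is line measurable, then $\xi$ is glued over $\tau\circ\phi^{-1}$ in $(\Omega,S,\phi M\phi^{-1})$.
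\end{lemma}

\begin{proof}
A port $x$ and its partner $Mx$ become the partners $\phi x$ and $\phi Mx$. The new half at $\phi x$ is a function of $N(x)$, obtained by moving the ports on each line as the labels of that line dictate. In the same way the new half at $\phi Mx$ is a function of $N(Mx)$. The new type of $\phi x$ is $\tau(x)$, and $\phi$ preserves $\mu$, so the conditional independence is inherited.
\end{proof}

\section{The contours of a Bernoulli shift}\label{sec:contours}

In this section we describe the Bernoulli shift $X=B^\bF$ as a tree of lines and construct its Markov approximations. By Stepin's theorem we may assume that $B=\{a,b\}\times K^4$ with a product measure. Here $a$ and $b$ both have positive mass, and each copy of $K$ is the same countable probability space $(K,\kappa)$, which is not a single atom. Indeed, such bases realize every entropy in $(0,\infty]$.

Let $D=X\times\{a,b,a^{-1},b^{-1}\}$, with the uniform measure on the second factor. We view $(x,s)\in D$ as a \textbf{dart} with \textbf{direction} $s$, based at $x$ and pointing to $sx$ in the Schreier tree. The label $x(e)$ provides a \textbf{pointer} $o(x)\in\{a,b\}$, and a \textbf{symbol} in $K$ for each of the four darts at $x$.

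Let $\iota(x,s)=(sx,s^{-1})$ be the reversal of darts. Let $\rho$ fix base points and rotate directions by $a\mapsto b\mapsto a^{-1}\mapsto b^{-1}\mapsto a$. The map $S=\rho\iota$ runs through the directions $b^{-1},a^{-1},b,a$ in turn, so
\begin{equation}\label{eq:face}
S^4(x,b^{-1})=([a,b]x,b^{-1}).
\end{equation}
Thus $(D,S)$ is a tower of height four over $(X,[a,b])$, which is a Bernoulli shift over $\bZ$.

The edges $\{x,o(x)x\}$ of the Schreier tree are \textbf{kept}, and all other edges are \textbf{legs}. The components of the graph of kept edges are the \textbf{pieces}. Let $M$ equal $\iota$ on the darts of legs and the identity on all other darts, and put $T=SM$. Let $c(d)$ be the direction of $d$ if $d$ lies on a leg, and let $c(d)=\circ$ otherwise. With $\bar s=s^{-1}$ we have $c(Md)=\overline{c(d)}$.

For a dart $d=(x,s)$, let $z(d)$ record $s$, the set of $g\in\bF$ for which $gx$ is in the piece of $x$, and the pointers of those points $gx$. Let $(Z,\zeta)$ be the space of such records, with the law of $z$. Note that $c$ is a function of $z$. Let $\hat z(d)$ consist of $z(d)$ and the symbol of $d$.

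\begin{lemma}\label{lem:pieces}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Each piece is a one-ended tree, and the darts based in it form one $T$-orbit. Hence $(D,S,M)$ is a tree of lines, and two darts lie in the same $\langle S,M\rangle$-orbit precisely when their base points lie in the same $\bF$-orbit.
\item $T$ descends to an aperiodic transformation of $(Z,\zeta)$, almost every orbit of which meets $\{c=a\}$.
\item The labeling $\hat z$ is glued along $T$ over $c$, and its translates under $\langle S,M\rangle$ generate the $\sigma$-algebra of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call $o(x)x$ the parent of $x$. The possible children of $x$ are $a^{-1}x$ and $b^{-1}x$, and they are children independently, with probabilities summing to one. So the descendants of $x$, among which we count $x$, form a nondegenerate critical Galton--Watson tree, which is finite. Any two points of a piece have a common ancestor, so the piece is one-ended.

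We have $T=\rho$ on the darts of legs and $T=\rho\iota$ on kept darts. By induction on the number of descendants of $x$, the $T$-orbit of $\iota(x,o(x))$ next runs through all darts based at descendants of $x$, ending with $(x,o(x))$. So the darts of a piece form one infinite $T$-orbit. The pieces and the legs form a forest, so $(D,T,M)$ is a tree of lines, and hence so is $(D,S,M)$. The orbits are as stated because $\langle S,M\rangle=\langle T,M\rangle$.

(2) Clearly $z(d)$ determines $z(Td)$. A periodic point would give a subtree of the Cayley tree that is one-ended and invariant under a nontrivial translation. This is impossible, since it would contain the axis. The pointers of the successive ancestors of a point are independent, so infinitely many equal $b$, and each of these gives a dart with $c=a$.

(3) Whether an edge $\{x,sx\}$ with $s\in\{a,b\}$ is a leg depends only on the label of $x$. So, given that it is a leg, the labels on the two halves of the Schreier tree remain independent. This shows that $\hat z$ is glued.

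On the darts of legs $\iota=M$, and on kept darts $\iota$ is a power of $T$ determined by $z$. Hence the $\sigma$-algebra generated by the translates of $\hat z$ is invariant under $\iota$ and under $\rho=S\iota$. It also measures the direction, pointer and symbol of a dart, so it is everything.
\end{proof}

By Lemma \ref{lem:pieces}(2) and the marker lemma \cite[\S6]{KM}, there are sets $\{c=a\}\supseteq A_1\supseteq A_2\supseteq\cdots$ in $Z$ that meet almost every orbit and satisfy $\zeta(A_k)\le2^{-k}$. A dart $d$ is a \textbf{$k$-top} if $z(d)\in A_k$, and then $Td$ is a \textbf{$k$-bottom}. Cutting after every $k$-top divides the $T$-orbits into finite \textbf{$k$-columns}. Fix increasingly fine finite partitions $\cP_k$ of $Z$ that separate points, such that $\cP_k$ determines the direction, the value of $c$, and membership in $A_1,\dots,A_k$.

Let $\{T^nd:n_0<n\le n_1\}$ be the $k$-column of $d$, and let $L=n_1-n_0$ be its height. The \textbf{letter} $q_k(d)$ is the following record:
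\begin{itemize}
\item the integers $n_0$ and $n_1$;
\item the $\cP_k$-cell of $z(T^nd)$ for $n_0<n\le n_1$;
\item the symbol of $T^nd$ for $n_0-k^2L<n\le n_1+k^2L$.
\end{itemize}
Let $Q_k$ be the countable set of letters of positive probability, and let $P_k$ be the law of $q_k$. The letter $q_{k+1}(d)$ determines $q_k(d)$, and the sequence $(q_k(d))_k$ determines $\hat z(d)$. The letter $q_k(d)$ also determines the letters of all darts in the $k$-column of $d$. So a letter of $Q_k$ that is not a $k$-top has a well-defined \textbf{successor}, and one that is not a $k$-bottom has a \textbf{predecessor}.

The symbols along a $T$-orbit are independent of each other and of $z$. This gives the following property, which is the reason for the long windows of symbols.
\begin{enumerate}[label=$(*)$]
\item Let $u\in Q_k$ be the letter of a $k$-top whose column has height $L$, and condition on $q_k(d)=u$. Then the $kL$ symbols of the darts $T^nd$ with $k^2L<n\le k^2L+kL$ are recorded in $q_{k+1}(d)$. They are independent with law $\kappa$, and independent of all other entries of $q_{k+1}(d)$.
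\end{enumerate}

Fix $1\le k\le m$ and write $P=P_m$. For $u\in Q_m$, define the \textbf{links}
\[
\ell^+(u)=\begin{cases}*&\text{if $u$ is a $k$-top,}\\ u&\text{otherwise,}\end{cases}
\qquad
\ell^-(u)=\begin{cases}*&\text{if $u$ is a $k$-bottom,}\\ \text{the predecessor of }u&\text{otherwise.}\end{cases}
\]
The maps $\ell^+$ and $\ell^-$ have the same law, and we write $P(\ell)$ for the mass of a link $\ell$. Put $c(*)=a$, so that $c(u)=c(\ell^+(u))$. Then $c^-(u):=c(\ell^-(u))$ is the value of $c$ at the previous dart of the $T$-orbit, and does not depend on $k$. We write $P(s)$ for the mass of $\{c=s\}$, so that $P(s)=P(\bar s)$.

We need two stationary Markov chains on $Q_m$ with one-letter law $P$. The chain $\nu_{k,m}$ has two-letter law
\[
\nu_{k,m}(u,v)=\frac{P(u)P(v)}{P(\ell^+(u))}\quad\text{if }\ell^+(u)=\ell^-(v),
\]
and zero otherwise. In other words, it concatenates independent $k$-columns labeled by $q_m$. In the chain $\lambda_m$, a letter $u$ with $c(u)=\circ$ is followed by its successor. If $c(u)\ne\circ$, then
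\[
\lambda_m(u,v)=\frac{P(u)P(v)}{P(c(u))}\quad\text{if }c^-(v)=\overline{c(u)},
\]
and zero otherwise.

\begin{lemma}\label{lem:face}
The line law of $q_m$ along $S$ is $\lambda_m$. In particular, $\lambda_m$ is ergodic.
\end{lemma}

\begin{proof}
Follow the $S$-orbit of a random dart forwards. If $d$ is not a port, then it is not a top and $Sd=Td$, so the next letter is the successor. If $d$ is a port, then $Sd=TMd$ lies in a piece that the orbit has not yet visited. By Lemma \ref{lem:pieces}(3), given the letters seen so far, $q_m(Sd)$ has law $P(\,\cdot\mid c^-=\overline{c(d)})$. So the line law is $\lambda_m$. It is ergodic because $(D,S)$ is.
\end{proof}

Given any tree of lines $(\Omega,S,M)$ and a labeling $\xi:\Omega\to Q_m$, put
\[
\theta_{k,m}(x)=\bigl(\ell^+(\xi(x)),\,\ell^-(\xi(Sx))\bigr)\quad\text{if }c(\xi(x))\ne\circ,
\]
and $\theta_{k,m}(x)=\circ$ otherwise. The involution on these types exchanges the two coordinates. Under $\lambda_m$, the type $(\ell_1,\ell_2)$ has mass
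\begin{equation}\label{eq:typemass}
P(\ell_1)P(\ell_2)/P(c(\ell_1))\quad\text{if }c(\ell_2)=\overline{c(\ell_1)},
\end{equation}
and zero otherwise. So the law of $\theta_{k,m}$ is invariant under the involution.

The next lemma lets us pass between contours and faces. Its point is that the law along the faces does not depend on $k$: only the gluing does.

\begin{lemma}\label{lem:switch}
Let $(\Omega,S,M)$ be a tree of lines, let $T=SM$, and let $\xi:\Omega\to Q_m$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Along $T$, the labeling $\xi$ has line law $\nu_{k,m}$ and is glued over $c$.
\item Along $S$, the labeling $\xi$ has line law $\lambda_m$ and is glued over $\theta_{k,m}$.
\end{enumerate}
The same holds for labelings $(\xi,\omega)$ with line laws $\nu_{k,m}\times\eta^\bZ$ and $\lambda_m\times\eta^\bZ$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:recipe}, each condition prescribes the law of the edge-labeled forest $\cT(S,M)=\cT(T,M)$. The line laws are Markov chains, and the types depend only on the letters at one node. So each recipe can be run one node at a time. We start from a letter with law $P$. On reaching a node along an edge, we sample the other letters at that node from a fixed \emph{node law}, conditioned on the letter of that edge. It suffices to check that the node laws agree.

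At a node $\{x\}$ we have $Sx=Tx$, and in both cases $\xi(Sx)$ is the successor of $\xi(x)$. At a node $\{x,Mx\}$ of ports, let $u,v,u',v'$ be the letters of $x,Sx,Mx,SMx$. The two $T$-lines read $(u,v')$ and $(u',v)$, while the two $S$-lines read $(u,v)$ and $(u',v')$. In both cases the quadruple has weight zero unless
\[
\ell^+(u)=\ell^-(v')=:\ell_1,\qquad \ell^+(u')=\ell^-(v)=:\ell_2,\qquad c(\ell_2)=\overline{c(\ell_1)}.
\]
When these hold, its weight in (a) is $\nu_{k,m}(u,v')\,\nu_{k,m}(u',v)/P(c(\ell_2))$. Its weight in (b) is $\lambda_m(u,v)\,\lambda_m(u',v')$ divided by \eqref{eq:typemass}. Both equal
\[
\frac{P(u)P(v)P(u')P(v')}{P(\ell_1)P(\ell_2)P(c(\ell_1))}.
\]
The last assertion follows, since in both cases $\omega$ consists of independent labels on the $\xi$-labeled tree.
\end{proof}

\section{Realizing the contours by edge slidings}

Our labelings will now have the form $(\xi,\omega)$, where $\xi$ is a letter and $\omega$ is auxiliary \textbf{noise}. The noise consists of \textbf{registers} $\omega_0,\omega_1,\dots$, each with values in the atomless space $(K^\bN,\kappa^\bN)$. From now on $\eta$ denotes the product law of all the registers. We will use repeatedly that the product of $K^\bN$ with a countable probability space is isomorphic to $K^\bN$.

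The first lemma refines a gluing by an edge sliding. To keep the sliding invertible, it stores the old arrangement of the edges in a register.

\begin{lemma}\label{lem:rematch}
Let $(\Omega,S,M)$ be a tree of lines. Let $(\xi,\omega)$ have line law $\lambda\times\eta^\bZ$ with $\lambda$ ergodic, and be glued over a type map $\tau$ that is line measurable for $\xi$. Suppose that the types of ports fall into two classes, \textbf{out} and \textbf{in}, which the involution exchanges.

Let $\theta$ be line measurable for $\xi$, with values in a countable set with an involution, and equal to $\circ$ exactly off the ports. Suppose that the law of $\theta$ is invariant under the involution, and that $\tau=f\circ\theta$ for a map $f$ commuting with the involutions. Let $A$ be the set of out-ports whose $\tau$-type has more than one $f$-preimage of positive mass.

Then for every $j\geq0$ there are $\phi\in[S]$ supported in $A$, and noise $\omega'$ differing from $\omega$ only in register $j$, such that:
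\begin{enumerate}[label=\textup{(\arabic*)}]
\item $(\xi,\omega')$ has line law $\lambda\times\eta^\bZ$ and is glued over $\theta$ in $(\Omega,S,\phi M\phi^{-1})$;
\item $\omega_j$ is line measurable for $(\xi,\omega'_j)$, and $\phi$ is line measurable for $(\xi,\omega')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tilde\theta(x)=\overline{\theta(Mx)}$ if $x$ is an out-port, and $\tilde\theta(x)=\theta(x)$ otherwise. Thus $\theta(x)$ is the type that an out-port asks for, and $\tilde\theta(x)$ is the type that its current edge supplies. We have $\tilde\theta(Mx)=\overline{\tilde\theta(x)}$ and $f\circ\tilde\theta=\tau$, so $\tilde\theta=\theta$ off $A$.

We claim that $(\xi,\omega,\tilde\theta)$ is glued over $\tilde\theta$. By symmetry it suffices to consider an out-port $x$. Given $\tau(x)$, the old halves $N(x)$ and $N(Mx)$ are independent. The value $\tilde\theta(x)$ is a function of $N(Mx)$ and determines $\tau(x)$, so they remain independent given $\tilde\theta(x)$. With the new labels, the half at $Mx$ is a function of $N(Mx)$, and the half at $x$ is a function of $N(x)$ and $\tilde\theta(x)$. This proves the claim.

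For an out type $i$, let $p_i$ be the law of $\theta$ conditioned on $\tau=i$. Condition on the $(\xi,\omega)$-line word of a line. By Lemma \ref{lem:recipe} and the symmetry of the law of $\theta$, the values $\tilde\theta(y)$ at its out-ports $y$ are independent, with laws $p_{\tau(y)}$. In particular, $\tilde\theta$ and $\theta$ have the same law.

Choose isomorphisms $J_i$ from $\kappa^\bN\times p_i$ to $\kappa^\bN$. Put $\omega'_j(y)=J_{\tau(y)}(\omega_j(y),\tilde\theta(y))$ at each out-port $y$, and leave all other noise unchanged. By the previous paragraph, $(\xi,\omega')$ has line law $\lambda\times\eta^\bZ$. Both $\omega_j$ and $\tilde\theta$ are line measurable for $(\xi,\omega'_j)$. By the claim, $(\xi,\omega')$ is glued over $\tilde\theta$.

The shift on $\lambda\times\eta^\bZ$ is ergodic and aperiodic, and $\theta,\tilde\theta$ are functions on it with the same law. So its full group contains an element that matches them and is supported where they differ. This lifts to a line measurable $\phi\in[S]$, supported in $A$, with $\theta\circ\phi=\tilde\theta$. By Lemma \ref{lem:slide}, $(\xi,\omega')$ is glued over $\tilde\theta\circ\phi^{-1}=\theta$ in $(\Omega,S,\phi M\phi^{-1})$.
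\end{proof}

The Bernoulli shift $X$ has no room for leftover noise, since its base may have very small entropy. So each step below also moves one symbol from every used register into the letters. In the limit, all of the noise has been absorbed. We call a port with $c\in\{a,b\}$ an out-port, and one with $c\in\{a^{-1},b^{-1}\}$ an in-port.

\begin{lemma}\label{lem:step}
Let $k\ge1$ and let $(\Omega,S,M)$ be a tree of lines. Suppose that $(\xi,\omega)$ has line law $\lambda_k\times\eta^\bZ$ and is glued over $\theta_{k,k}$. Then there are a labeling $(\xi',\omega')$ and $\phi\in[S]$ with $d_u(\phi,\id)\le2^{-k}$ such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $(\xi',\omega')$ has line law $\lambda_{k+1}\times\eta^\bZ$ and is glued over $\theta_{k+1,k+1}$ in $(\Omega,S,\phi M\phi^{-1})$;
\item $\xi(x)$ is the image of $\xi'(x)$ under the natural map $Q_{k+1}\to Q_k$;
\item for $j<k$, the register $\omega'_j(x)$ is $\omega_j(x)$ with its first symbol removed, and the removed symbol is a function of $\xi'(x)$;
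\item $\omega'_j=\omega_j$ for $j>k$, and $\omega_k$ is line measurable for $(\xi',\omega'_k)$;
\item $\phi$ is line measurable for $(\xi',\omega')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first refine the letters, working along $T=SM$. By Lemma \ref{lem:switch}, along $T$ the labeling has line law $\nu_{k,k}\times\eta^\bZ$ and is glued over $c$. In particular, the letters divide each $T$-line into finite $k$-columns.

Consider one column, with height $L$, top $x$, and top letter $u=\xi(x)$. We choose $u'\in Q_{k+1}$ with law $P_{k+1}(\,\cdot\mid q_k=u)$ as follows. By $(*)$, such a letter consists of $kL$ independent symbols and an independent remainder, whose law we call $p_u$.
\begin{itemize}
\item For the $kL$ symbols, remove the first symbol from each of the registers $0,\dots,k-1$ at each of the $L$ points of the column. List them by position in the column and then by register.
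\item For the remainder, apply to $\omega_k(x)$ a fixed isomorphism from $\kappa^\bN$ to $p_u\times\kappa^\bN$. The first coordinate is the remainder, and the second is the new content of register $k$ at $x$.
\end{itemize}
Put $\xi'(x)=u'$, and let $\xi'$ run through the successive predecessors of $u'$ on the rest of the column. Do this in every column, and call the resulting noise $\omega^\circ$.

Then (2) holds. The letter $\xi'(y)$ determines both the position of $y$ in its column and the letter $u'$ at the top. So it determines the symbols removed at $y$, which gives (3) for $\omega^\circ$. Also, $\omega_k(y)$ is a function of $\xi'(y)$ and $\omega^\circ_k(y)$.

Given the $\xi$-word of a $T$-line, its columns are refined independently with the correct conditional laws, and the remaining noise is independent of these choices. So along $T$ the labeling $(\xi',\omega^\circ)$ has line law $\nu_{k,k+1}\times\eta^\bZ$. It is a function of the old $T$-line word, so it is still glued over $c$. By Lemma \ref{lem:switch}, along $S$ it has line law $\lambda_{k+1}\times\eta^\bZ$ and is glued over $\theta_{k,k+1}$.

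Now apply Lemma \ref{lem:rematch} with $\tau=\theta_{k,k+1}$, $\theta=\theta_{k+1,k+1}$ and $j=k$. The map $f$ replaces each link that is the letter of a $k$-top by $*$. The remaining hypotheses hold by Lemma \ref{lem:face} and \eqref{eq:typemass}. The second link of an out-port is never $*$, because it has $c\in\{a^{-1},b^{-1}\}$. So the $\tau$-type of an out-port has only one preimage unless that port is a $k$-top. The resulting $\phi$ is therefore supported on a set of measure at most $\zeta(A_k)\le2^{-k}$. Only register $k$ changes, and (1), (4) and (5) follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:commutator}]
Let $Y=[0,1]^{\bF'}$ and $\Omega=Y\times\{0,1,2,3\}$. Define $S(y,i)=(y,i+1)$ for $i<3$ and $S(y,3)=(wy,0)$. Let $M_0$ be the involution that exchanges $(y,0)$ with $(ty,2)$ and fixes all other points. Then $(\Omega,S,M_0)$ is a tree of lines, and its orbit relation restricted to $Y\times\{0\}$ is that of $\bF'$. The labeling $(y,i)\mapsto(y(e),i)$ generates the $\sigma$-algebra under $\langle S,M_0\rangle$. It is glued over the type map that calls the points with $i=0$ out and those with $i=2$ in.

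\smallskip
\emph{The first approximation.} By \eqref{eq:face} and Lemma \ref{lem:face}, the shift on $\lambda_1\times\eta^\bZ$ is a tower of height four, whose base is the set where the direction is $b^{-1}$. The transformation of that base is a factor of a Bernoulli shift and has infinite entropy. By Ornstein's theorems it is isomorphic to the shift on $[0,1]^\bZ$. We may therefore replace the labeling of $\Omega$ by a labeling $(\xi_1,\omega^0)$ with line law $\lambda_1\times\eta^\bZ$, in such a way that each is line measurable for the other and $\xi_1$ has direction $b^{-1}$ exactly on $Y\times\{0\}$.

Every point of $X$ is the base of exactly one dart with $c\in\{a,b\}$. So the sets $\{c\circ\xi_1\in\{a,b\}\}$ and $\{c\circ\xi_1\in\{a^{-1},b^{-1}\}\}$ both have measure $1/4$. Choose a line measurable $\psi\in[S]$ carrying $Y\times\{0\}$ onto the first set and $Y\times\{2\}$ onto the second. By Lemma \ref{lem:slide}, in $(\Omega,S,\psi M_0\psi^{-1})$ the labeling is glued over the type map that records only whether $\xi_1$ is the letter of an out-port, an in-port, or neither.

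Apply Lemma \ref{lem:rematch} with $\theta=\theta_{1,1}$ and $j=0$. We obtain $\phi\in[S]$ and noise $\omega^1$. Put $\phi_0=\phi\psi$ and $M_1=\phi_0M_0\phi_0^{-1}$. Then $(\xi_1,\omega^1)$ satisfies the hypothesis of Lemma \ref{lem:step} in $(\Omega,S,M_1)$ with $k=1$.

\smallskip
\emph{The limit.} Applying Lemma \ref{lem:step} repeatedly gives labelings $(\xi_k,\omega^k)$ and involutions $M_{k+1}=\phi_kM_k\phi_k^{-1}$, with $d_u(\phi_k,\id)\le2^{-k}$ for $k\ge1$. The products $\phi_k\cdots\phi_1\phi_0$ converge to some $\Phi\in[S]$, and the $M_k$ converge uniformly to $M_\infty=\Phi M_0\Phi^{-1}$. Thus $\langle S,M_\infty\rangle$ has the same orbits as $\langle S,M_0\rangle$.

Fix $k$ and a finite set $F$ of words in two letters. We claim that $(\xi_k(g(S,M_\infty)x))_{g\in F}$ on $\Omega$ has the same law as $(q_k(g(S,M)d))_{g\in F}$ on $D$. The first law is the limit, as $m\to\infty$, of the laws of $(\xi_k(g(S,M_m)x))_{g\in F}$. For $m\geq k$, Lemma \ref{lem:switch} shows that these are given by the recipe of Lemma \ref{lem:recipe} along $SM_m$, over $c$, applied to the image of $\nu_{m,m}$ in $Q_k^\bZ$. By Lemma \ref{lem:pieces}(3), the second law is given by the same recipe, applied to the law of $(q_k(T^nd))_{n\in\bZ}$.

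In both line laws the letter at the root comes from a letter with law $P_m$, which determines its whole $m$-column. So on a window $[-r,r]$ they differ in total variation by at most $(2r+1)2^{-m}$. For the words in $F$, the recipe consults only a bounded window on each of a bounded number of lines. Each line other than the root line is conditioned on one of four events of fixed positive probability. The claim follows on letting $m\to\infty$.

\smallskip
\emph{No information is lost.} Let $\cL$ be the smallest $S$-invariant $\sigma$-algebra on $\Omega$ for which all the $\xi_k$ are measurable. Let $\cG$ be the smallest $\langle S,M_\infty\rangle$-invariant $\sigma$-algebra containing $\cL$. We show that $\cG$ is everything.

Fix a register $j\ge0$. By Lemma \ref{lem:step}(3), the $i$-th symbol of $\omega^{j+1}_j(x)$ is removed at step $j+i$, and so it is a function of $\xi_{j+i+1}(x)$. Hence $\omega_j^{j+1}$ is $\cL$-measurable, and so are the later contents of this register, which are tails of it. The earlier contents $\omega^0_j=\dots=\omega^j_j$ are line measurable for $(\xi_{j+1},\omega_j^{j+1})$, by Lemma \ref{lem:step}(4) or, for $j=0$, by Lemma \ref{lem:rematch}(2). Thus every $\omega^k$ is $\cL$-measurable.

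It follows that the exponents of all the $\phi_k$ are $\cL$-measurable, and hence so are those of $\Phi$ and $\Phi^{-1}$. So $\cG$ is invariant under $\Phi$, and therefore under $M_0=\Phi^{-1}M_\infty\Phi$. It also measures $(\xi_1,\omega^0)$, which generates under $\langle S,M_0\rangle$. So $\cG$ is the whole $\sigma$-algebra.

\smallskip
\emph{Conclusion.} The labels $(\xi_k)_k$ generate under $\langle S,M_\infty\rangle$. By Lemma \ref{lem:pieces}(3), the labels $(q_k)_k$ generate under $\langle S,M\rangle$. The two processes have the same law. So there is an isomorphism $D\to\Omega$ that carries $S$, $M$ and $q_k$ to $S$, $M_\infty$ and $\xi_k$. It preserves directions, so it restricts to an isomorphism
\[
\Theta:X\times\{b^{-1}\}\to Y\times\{0\}.
\]
By Lemma \ref{lem:pieces}(1), $\Theta$ carries $\bF$-orbits onto $\bF'$-orbits. It commutes with $S^4$, so by \eqref{eq:face} it carries $[a,b]$ to $w$.
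\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C$ be an infinite cyclic group, identified with $\langle[a,b]\rangle\le\bF$, with $\langle w\rangle\le\bF'$, and with $\langle h\rangle\le H$. Then
\[
\bF*_CH=\langle H,a,b\mid[a,b]=h\rangle\qquad\text{and}\qquad\bF'*_CH=H*\langle t\rangle.
\]
So the second assertion follows from Theorem \ref{thm:commutator} and Lemma \ref{lem:amalgam}.

A closed surface with $\chi<0$ is the connected sum of a torus and a closed surface other than the sphere. Hence $\pi_1(\Sigma)=\langle H,a,b\mid[a,b]=h\rangle$ with $H=\bF_{-\chi}$, where $h\ne e$ is a product of commutators or of squares of the generators. So every Bernoulli shift over $\pi_1(\Sigma)$ is orbit equivalent to the Bernoulli shift over $\bF_{1-\chi}$ with base $[0,1]$. By \cite{Bowen:Coinduced}, that action is orbit equivalent to every other Bernoulli shift over $\bF_{1-\chi}$.
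\end{proof}

\begin{remark}
The orbit equivalence in Theorem \ref{thm:commutator} comes from the single edge sliding $\Phi$, but we have no control over how far $\Phi$ moves points. Some loss of control is unavoidable. By \cite{Bowen:Integrable}, an accessible group that is integrably orbit equivalent to a free group is virtually free, so the orbit equivalences for surface groups in Theorem \ref{thm:main} cannot be integrable.
\end{remark}

\end{document}
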